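\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\per}{\mathrm{per}}

\title[The classical limit of the $\varphi^4_4$ Hamiltonian]
{On the classical limit of the $\varphi^4$ quantum field Hamiltonian in four space-time dimensions}
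\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Classical limit, coherent states, $\varphi^4_4$ model, running coupling constant, flow equation.}
\subjclass[2020]{81R30, 81T08, 81T17, 81Q20}

\begin{document}

\begin{abstract}
We determine the classical limit of the real-time dynamics of the $\varphi^4$ Hamiltonian in three space dimensions when the lattice spacing $e^{-\tau/\eps}$ is exponentially small in Planck's constant $\eps$ and the volume tends to infinity. For small $\tau$ and small classical data, both independent of $\eps$, coherent states propagate in norm, for all times, along the solutions of a cubic Klein--Gordon equation. The coupling constant of this equation differs from that of the Hamiltonian: it is divided by $1+9\tau/8\pi^2$. The proof combines perturbation theory to order $1/\eps$, correlation inequalities, and a form of Hepp's method based on complex Euclidean sources.
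\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

According to Bohr's correspondence principle, a quantum system obeys the classical equations of motion when its action is large compared with Planck's constant $\eps$. Hepp \cite{He} made this precise with coherent states. As $\eps\to0$, their centre moves along a classical orbit and their shape is deformed by a Bogoliubov transformation. The method applies to infinitely many degrees of freedom, in particular to many-boson systems \cite{GV}. It has a counterpart for general states in the theory of Wigner measures \cite{AN}.

For self-interacting relativistic fields, the classical limit of $P(\varphi)_2$ was studied by Hepp and by Donald \cite{Do}. Ammari and Zerzeri \cite{AZ} proved the norm approximation of coherent states for a large class of interactions with cutoffs, and it was recently extended to all orders in \cite{AMZ}. Ammari and Falconi \cite{AF} removed the ultraviolet cutoff in the Nelson model. None of these models needs a renormalization of the coupling constant, and in each case the limit is the equation that one reads off the Hamiltonian.

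The $\varphi^4$ interaction in four space-time dimensions is of a different nature. With an ultraviolet cutoff at distance $a$, its loop expansion proceeds in powers of $\eps\log(1/a)$. The classical limit and the removal of the cutoff therefore compete when $\log(1/a)$ is of order $1/\eps$, and diagrams with any number of loops then contribute at leading order. Since the scaling limits of the lattice model are Gaussian \cite{AD}, an interacting theory can only be seen in a joint limit. The question is whether a classical dynamics survives when the cutoff is this large, and if so which one.

We answer this question for $a=e^{-\tau/\eps}$, with $\tau>0$ small and fixed. Take the lattice Hamiltonian whose classical interaction is $\frac14u^4$, renormalize its mass, and let the volume tend to infinity at any rate. We prove that coherent states propagate in norm along the solutions of
\begin{equation}\label{nlkg}
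\partial_t^2u-\Delta_x u+u+\lambda u^3=0\quad\text{on }\R\times\R^3,\qquad
\lambda=\Big(1+\frac{9\tau}{8\pi^2}\Big)^{-1}.
\end{equation}
So there is a classical limit, but it is not the classical theory that was quantized. The vacuum fluctuations screen the interaction by the amount that the one-loop renormalization group predicts. To our knowledge this is the first derivation of a classical field equation from a real-time dynamics in which the coupling constant undergoes a finite, nontrivial renormalization. The result holds for all times. It has two restrictions: $\tau$ and the classical data must lie below thresholds which do not depend on $\eps$. We do not treat large $\tau$ or large data.

The Euclidean side of the problem has a long history. The flow of the coupling in the weakly coupled lattice model was controlled in \cite{GK,FMRS,HT,BBS}, and semiclassical limits of Euclidean measures in dimensions two and three were obtained in \cite{BG,KM}. We need something different, namely control of the generating functional for \emph{complex} sources of size $\eps^{-1/2}$, and we prove it directly. We use Polchinski's equation \cite{Po}, written for the force as in \cite{Du}, with large-order bounds in the spirit of \cite{dCR,Ke}. The remainder is estimated along the scale decomposition of the interacting field, as in \cite{GM}. The idea of closing such estimates with correlation inequalities and a continuity argument comes from \cite{BFS}. The preparation of coherent states by Euclidean sources is familiar in physics, see for instance \cite{MP}. Here the sources are built from an almost analytic extension of the classical solution to complex times, and this is what gives access to real time.

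{Overview of the paper}: The model and the main result (Theorem \ref{main}) are presented in Section \ref{s2}. Section \ref{s3} carries out the renormalization and identifies the effective coupling. In Section \ref{s4} we discuss the classical equation and the quadratic dynamics, and then prove the theorem.

\section{Preliminaries and main results}\label{s2}

Let $\Lambda=(a\mathbb Z/L\mathbb Z)^3$, where $L/a$ is an even integer, and write $\int_\Lambda=a^3\sum_{x\in\Lambda}$. On $L^2(\R^\Lambda)$ let $\varphi(x)$ be the coordinate operators and $\pi(x)=-ia^{-3}\partial/\partial\varphi(x)$. The Hamiltonian is
\begin{equation}\label{ham}
H=\int_\Lambda\Big(\frac12\pi^2+\frac12|\nabla_a\varphi|^2+\frac{1+\nu}2\varphi^2+\frac\eps4\varphi^4\Big)-E .
\end{equation}
Here $\nabla_a$ is the nearest-neighbour gradient, $\nu\in\R$ is a mass counterterm, and $E$ is such that the normalized positive ground state $\Omega$ satisfies $H\Omega=0$. The fields $\sqrt\eps\,\varphi$ and $\sqrt\eps\,\pi$ obey the commutation relations with Planck's constant $\eps$. In these variables $\eps H$ is the quantization of an energy with quartic term $\frac14u^4$, and $e^{-itH}$ is its evolution. We consider the following regime.

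\medskip\noindent
{\bf (A1)} $\eps\to0$, $a=e^{-\tau/\eps}$ with a fixed $\tau\in(0,\tau_0]$, and $L=L(\eps)\to\infty$.
\medskip

Let $\phi(s,x)$, $(s,x)\in\R\times\Lambda$, be the stationary Euclidean process of $H$, with expectation $\E$ (see \cite{GJ,Si}). We write $(f,g)=\int fg$ for the bilinear pairing and $\phi(f)=(\phi,f)$. Compactly supported functions on $\R^4$ are viewed as functions on $\R\times\Lambda$ once $L$ is large. Put $f^\theta(s,x)=\overline{f(-s,x)}$, and extend $\theta$ antilinearly and multiplicatively to functionals by $\phi(f)^\theta=\phi(f^\theta)$. A square integrable functional $F$ of the field at times $s\le0$ defines a vector $[F]=\E(F\,|\,\phi(0,\cdot))\,\Omega$. The Feynman--Kac formula says that
\begin{equation}\label{fk}
\la[F'],[F]\ra=\E(F'^\theta F),\qquad e^{-rH}[e^{\phi(f)}]=[e^{\phi(f(\cdot+r))}]\quad(r\ge0),
\end{equation}
where $f$ is translated in $s$. We denote by $\T$ the space of complex functions in $C_c^\infty(\R^4)$ supported in $\{s\le0\}$.

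Let $u$ be a smooth real solution of \eqref{nlkg}. We assume that it has a small extension to complex times.

\medskip\noindent
{\bf (A2)} There are functions $U_t\in C_c^\infty(\R^4)$, smooth in $t\in\R$ and with supports locally bounded in $t$, such that $U_t^\theta=U_t$ and
\[
\partial_s^nU_t(0,x)=(-i\partial_t)^nu(t,x)\quad(n\ge0),\qquad
\sum_{i=0}^2\int\|\partial_s^iU_t(s,\cdot)\|_{H^{5-i}(\R^3)}\,ds\le\rho_0 .
\]

This holds whenever the Cauchy data of $u$ are in $C_c^\infty(\R^3)$ and small in $H^6\times H^5$ (Lemma \ref{lift}). The Taylor series of $U_t$ at $s=0$ is that of $u(t-is,x)$. Hence, with $\Delta=\partial_s^2+\Delta_x$, the source
\begin{equation}\label{source}
j_t=1_{\{s<0\}}\,\big(-\Delta U_t+U_t+\lambda U_t^3\big)
\end{equation}
belongs to $\T$. For a polynomial $Q(\eta)$ in the variables $\eta(K)$, $K\in\T$, we define
\begin{equation}\label{coh}
\Xi_t(Q)=\frac{\big[\,Q(\phi-U_t/\sqrt\eps)\;e^{\phi(j_t)/\sqrt\eps}\,\big]}{\big\|[e^{\phi(j_t)/\sqrt\eps}]\big\|}.
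\end{equation}
The denominator is nonzero by Proposition \ref{complex}. The vector $\Xi_t(1)$ is the coherent state centred at $(u(t),\partial_tu(t))$, and $Q$ describes excitations above it. For a free field, \eqref{coh} with $Q=1$ is the usual Weyl coherent state.

The excitations live in a Fock space. Let
\[
A_t=-\Delta+1+3\lambda U_t^2,\qquad G_t=A_t^{-1}\quad\text{on }\R^4 .
\]
We take $\rho_0$ so small that $|3\lambda U_t^2|\le\frac12$. The form $\la K',K\ra_t=(K'^\theta,G_tK)$ is then nonnegative on $\T$, see \eqref{green}. Let $\h_t$ be the Hilbert space it defines and $[K]_t$ the class of $K$. Let $\mathcal F_t$ be the symmetric Fock space over $\h_t$, with vacuum $\Omega_t$ and creation operators $\fa^*$. Using Wick ordering with respect to $G_t$, we associate a vector $[Q]_t\in\mathcal F_t$ with each polynomial by
\[
\big[:\!\eta(K_1)\cdots\eta(K_n)\!:\big]_t=\fa^*([K_1]_t)\cdots\fa^*([K_n]_t)\,\Omega_t .
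\]
These vectors are dense, and $\la[Q']_t,[Q]_t\ra$ is the Gaussian moment of $Q'^\theta Q$ with covariance $G_t$.

We can now state the main result.

\begin{thm}\label{main}
There are $\tau_0,\rho_0>0$ with the following property. Assume {\rm(A1)}. Then one can choose $\nu=\nu(\eps)$ so that, for every solution $u$ of \eqref{nlkg} satisfying {\rm(A2)}, there are unitary Bogoliubov transformations $\mathcal U(t):\mathcal F_0\to\mathcal F_t$, independent of $\eps$, and real phases $\omega_\eps(t)$ such that
\begin{equation}\label{mainlim}
\lim_{\eps\to0}\big\|e^{-itH}\Xi_0(Q)-e^{i\omega_\eps(t)}\,\Xi_t(Q')\big\|=\big\|\,\mathcal U(t)[Q]_0-[Q']_t\big\|
\end{equation}
for all $t\in\R$ and all polynomials $Q,Q'$. Moreover $\|\Xi_t(Q)\|\to\|[Q]_t\|$, and for real $f\in C_c^\infty(\R^3)$
\begin{equation}\label{conc}
\Big\|\Big(\sqrt\eps\,\varphi(f)-\int fu(t)\,dx\Big)\,\Xi_t(Q)\Big\|=O(\sqrt\eps).
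\end{equation}
\end{thm}

\begin{remark}
(i) The right side of \eqref{mainlim} can be made arbitrarily small by the choice of $Q'$. So \eqref{mainlim} is the norm approximation of \cite{He,AZ}, in a form that does not require a common Hilbert space for all $\eps$.

(ii) The counterterm is explicit. It is the perturbation series which gives the two-point function its free value at zero momentum, truncated at an order proportional to $1/\eps$; see \eqref{nu}.

(iii) The constant $\lambda$ does not appear in $H$. By the corollary below, the limit of the Heisenberg field solves \eqref{nlkg}. Unless it vanishes, it does not solve the equation with the bare coupling $1$.

(iv) Cutoffs that grow more slowly are covered by the same proof, see Remark \ref{slow}.
\end{remark}

\begin{cor}
Under the assumptions of Theorem \ref{main}, let $\Psi_\eps=\Xi_0(Q)$ with $\|[Q]_0\|=1$, and let $\varphi(t,f)=e^{itH}\varphi(f)e^{-itH}$. For all $t_1,\dots,t_n\in\R$ and all real $f_1,\dots,f_n\in C_c^\infty(\R^3)$,
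\[
\lim_{\eps\to0}\big\la\Psi_\eps,\;e^{i\sqrt\eps\varphi(t_1,f_1)}\cdots e^{i\sqrt\eps\varphi(t_n,f_n)}\,\Psi_\eps\big\ra=\exp\Big(i\sum_{r=1}^n\int f_r\,u(t_r)\,dx\Big).
\]
\end{cor}

\begin{proof}
By \eqref{conc}, the operator $e^{i\sqrt\eps\varphi(f)}-e^{i\int fu(t)}$ sends $\Xi_t(Q')$ to a vector that tends to zero. Its norm is at most $2$, so by \eqref{mainlim} it does the same to $e^{-itH}\Psi_\eps$. Each unitary in the product therefore acts on $\Psi_\eps$ as a scalar in the limit.
\end{proof}

\noindent{\sl Outline of the proof of Theorem \ref{main}.}
By \eqref{fk}, the operator $i\partial_t-H$ acts on $\Xi_t(1)$ through $\D=i\partial_t+\partial_s$ applied to the source. Up to a scalar, the result is an insertion of $\eps^{-1/2}\phi(A_tY_t)$, where $Y_t=1_{\{s<0\}}\D U_t$. This term looks large. But $Y_t$ vanishes to infinite order at $s=0$, and the Euclidean field equation turns the insertion into a quadratic term of order one, provided that $\lambda$ is the true effective coupling. To prove this in norm we need the mean of $\phi$ in the presence of a complex source, up to one loop.

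Section \ref{s3} supplies this information. Perturbation theory is summed to order $M\approx c_0/\eps$. The terms of order $m\le M$ are bounded by $(c\,\eps M)^m$, so the remainder is $e^{-M}$, even after multiplication by the powers of $1/a$ that a crude estimate produces. This is where $\tau$ has to be small. The same exponential accuracy absorbs the oscillations of the complex weights, and this is where the data have to be small.

\section{Renormalization}\label{s3}

In this section $\eps$ is small, $L\ge2$, and $\ell=\log(1/a)$ is any number in $[3,\tau_0/\eps]$. We set $\lambda=(1+9\eps\ell/8\pi^2)^{-1}$. Constants, written $c$ or implied by $\lesssim$, do not depend on $\eps$, $a$ or $L$.

\subsection{Scale decomposition}

Let $\X=\R\times a\mathbb Z^3$. Fields are functions on $\X$ of period $L$ in space, and pairings and $L^p$ norms are taken over one period. Convolution kernels live on $\X$, and the superscript ``per'' denotes their periodization. Let $C$ be the convolution operator with symbol $(1+|p|_a^2)^{-1}$, where
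\[
|p|_a^2=p_0^2+\sum_{i=1}^34a^{-2}\sin^2(ap_i/2).
\]
It is a convolution with a probability measure on $\X$, so it also acts on functions on $\R^4$ and commutes with derivatives. For sources we use the norm $\|j\|_*=\int\|j(s,\cdot)\|_{H^3}\,ds$. Writing the kernel of $C$ as $e^{-w|s|}/2w$, with $w\ge1$ the lattice frequency, and using Sobolev's inequality, we get
\begin{equation}\label{Cj}
\|Cj\|_{C^1}+\sup_{y\in\R^4,\ |\alpha|\le1}\|\partial^\alpha Cj(\cdot+y)\|_{L^2}+(\bar\jmath,Cj)^{1/2}\lesssim\|j\|_* .
\end{equation}

Fix a smooth radial nonincreasing function $\chi$ on $\R^4$, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. For $0\le\sigma\le\ell$ we always write $k=e^\sigma$. Put $\chi_\sigma(p)=\chi(p/k)$ for $1\le\sigma\le\ell-1$. On the two remaining unit intervals, interpolate linearly to $\chi_0=0$ and $\chi_\ell=1$. Define
\[
\dot C_\sigma=(\partial_\sigma\chi_\sigma)\,C,\qquad C^>_\sigma=(1-\chi_\sigma)\,C=\int_\sigma^\ell\dot C_{\sigma'}\,d\sigma' .
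\]
For $\sigma\le\ell-1$ the symbol of $\dot C_\sigma$ is supported inside the Brillouin zone, so its kernel extends to a smooth function on $\R^4$. Integration by parts in $p$ gives
\begin{equation}\label{kernel}
|\partial^\alpha\dot C_\sigma(y)|\lesssim k^{2+|\alpha|}(1+k|y|)^{-10},\qquad|\alpha|\le4 .
\end{equation}
For $\sigma>\ell-1$ the same bound holds with $\alpha=0$ and $y\in\X$. In particular $\int_\X|C^>_\sigma(y)|(1+k|y|)^3dy\lesssim k^{-2}$.

A \emph{form} of odd degree $n$ is a symmetric $n$-linear map $T$ from functions on $\X$ to functions on $\X$ which commutes with translations and with the reflections of the coordinates. We abbreviate $T(v,\dots,v)$ to $T(v)$ and denote its differential by $DT(v)$. Consider the representations
\[
T(v_1,\dots,v_n)(x)=\sum_\alpha\int\prod_{i=1}^n\partial^{\alpha_i}v_i(x+y_i)\,\mu_\alpha(dy),\qquad x\in\X,
\]
which are valid for all $v_i\in C^2_b(\R^4)$. Here the $\mu_\alpha$ are measures on $(\R^4)^n$, with $|\alpha_i|\le1$ if $n\ge3$ and $|\alpha_1|\le2$ if $n=1$. Set
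\[
\|T\|_\sigma=\inf\sum_\alpha k^{|\alpha|}\int(1+k|y|)^3\,|\mu_\alpha|(dy),\qquad|y|=\max_i|y_i| .
\]
For $\sigma>\ell-1$ the infimum is restricted to representations with $\alpha=0$ and $y\in\X^n$. Since $T$ depends only on the values on $\X$, a representation may be evaluated on any smooth extension of its arguments.

Let
\[
\sL_\sigma T(v)=\frac12\iint\dot C^\per_\sigma(y-y')\,\frac{\delta^2T(v)}{\delta v(y)\,\delta v(y')}\,dy\,dy' .
\]
For $n=1,3$, the \emph{nonlocal part} of $T$ is $T^\perp(v)=T(v)-T(1)\,v^n$.

\begin{lem}\label{algebra}
Let $T$ have degree $n$, and let $\sigma\le\sigma'$ and $k'=e^{\sigma'}$. Then $\|T\|_\sigma\le\|T\|_{\sigma'}$, and
\begin{gather}
\|\sL_\sigma T\|_\sigma\lesssim n^2k^2\|T\|_\sigma,\qquad\|DT\,\dot C_\sigma T'\|_\sigma\lesssim nk^{-2}\|T\|_\sigma\|T'\|_\sigma,\label{alg1}\\
\|T^\perp\|_\sigma\lesssim(k/k')\,\|T\|_{\sigma'}\quad(n=3),\qquad\|T^\perp\|_\sigma\lesssim(k/k')^2\,\|T\|_{\sigma'}\quad(n=1).\label{alg2}
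\end{gather}
\end{lem}

\begin{proof}
Monotonicity is clear. In \eqref{alg1}, the derivatives on the contracted arguments fall on $\dot C_\sigma$. We then use \eqref{kernel} and the fact that the weight is submultiplicative. If $T'$ is linear, we first write $\dot C_\sigma T'=T'\dot C_\sigma$, so that its derivatives fall on $\dot C_\sigma$ too.

For \eqref{alg2} we may assume $\sigma\le\ell-1$, since otherwise $k'\le ek$. Take a representation of $T$ at scale $\sigma'$. Let $d=1$ if $n=3$ and $d=2$ if $n=1$. Terms with at least $d$ derivatives gain a factor $(k/k')^d$ directly. From each of the other terms, subtract its Taylor polynomial at $y=0$, up to total order $d-1$ in derivatives. These polynomials add up to $T(1)v^n$, because for $n=1$ the first order part vanishes by reflection symmetry. For $k|y|\le1$, the integral form of the remainder has norm at most $ck^{|\alpha|}(k|y|)^{d-|\alpha|}$. For $k|y|\ge1$, we keep the terms separately and get $ck^{|\alpha|}(k|y|)^3$. Both bounds are at most $c(k/k')^dk'^{|\alpha|}(1+k'|y|)^3$.
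\end{proof}

\subsection{Perturbation theory at large order}

We define polynomials $F^\sigma_m=\sum_nF^\sigma_{m,n}$, for $m\ge1$, by the flow equation
\begin{equation}\label{flow}
\partial_\sigma F_m+\sL_\sigma F_m=\sum_{m_1+m_2=m}DF_{m_1}\dot C_\sigma F_{m_2},\qquad
F^\ell_m(v)=\delta_{m1}v^3+\nu_mv,\qquad F^0_{m,1}(1)=0 .
\end{equation}
Here $F_{m,n}$ is a form of odd degree $n\le2m+1$. The system is solved by induction, upwards in $m$ and downwards in $n$. The last condition determines the real number $\nu_m$. We call $h=m-(n-1)/2$ the number of loops.

\begin{prop}\label{large}
There are constants $\kappa,c_1$ such that, if $m\le M$ and $B\ge\max(c_1M,\ell)$, then
\[
\|F^\sigma_{m,n}\|_\sigma\le\kappa^mB^hk^{3-n}\quad(n\ge3),\qquad
\|(F^\sigma_{m,3})^\perp\|_\sigma\le\kappa^mB^{m-2},\qquad
\|F^\sigma_{m,1}\|_\sigma\le\kappa^mB^{m-1}k^2 .
\]
\end{prop}

\begin{proof}
Define $b_{m,n}$ for $n\ge3$, $b'_m$ and $b_{m,1}$ as the best constants that can replace $\kappa^m$ in these three inequalities, uniformly in $\sigma$. Put
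\[
b_m=b'_m+\sum_nb_{m,n},\qquad S_m=\sum_{m_1+m_2=m}b_{m_1}b_{m_2}.
\]
Let $R_{m,n}=\partial_\sigma F_{m,n}$, as given by \eqref{flow}. The number of loops is additive in the quadratic term, and $F_{m,n+2}$ has one loop less than $F_{m,n}$.

For $n\ge5$, \eqref{alg1} gives
\[
\|R_{m,n}\|_\sigma\lesssim B^hk^{3-n}\Big(\frac{n^2}Bb_{m,n+2}+n\sum_{m_1+m_2=m}\ \sum_{n_1+n_2=n+1}b_{m_1,n_1}b_{m_2,n_2}\Big).
\]
Integration from $\ell$ down to $\sigma$ gains a factor $1/(n-3)$. Since $n\le2M+1$, the first term can be absorbed when $c_1$ is large. Summing over $n$, we obtain $\sum_{n\ge5}b_{m,n}\lesssim S_m$.

For $n=3$, each quadratic term contains a linear form, which carries one power of $B$ less than its number of loops. Hence $\|R_{m,3}\|_\sigma\lesssim B^{m-2}S_m$. Integrating from $\ell$ and using \eqref{alg2}, we get $b'_m\lesssim S_m$. The local part costs a factor $\ell\le B$, so $b_{m,3}\lesssim\delta_{m1}+S_m$.

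For $n=1$ we have
\[
R_{m,1}(v)=-3\dot C^\per_\sigma(0)\,F_{m,3}(1)\,v+R'(v),\qquad\|R'\|_\sigma\lesssim k^2B^{m-2}S_m .
\]
Integrate the local part from $0$. This gives $|F^\sigma_{m,1}(1)|\lesssim k^2B^{m-1}(\delta_{m1}+S_m)$. Only $R'$ contributes to the nonlocal part. Integrating it from $\ell$ and using \eqref{alg2} gives $\|(F^\sigma_{m,1})^\perp\|_\sigma\lesssim\ell k^2B^{m-2}S_m$.

Altogether $b_m\le c(\delta_{m1}+S_m)$, with $c$ independent of $M$ and $B$. Comparison with the Catalan numbers yields $b_m\le\kappa^m$.
\end{proof}

From now on
\begin{equation}\label{nu}
M=\lfloor c_0/\eps\rfloor,\qquad B=c_2M,\qquad\nu=\sum_{m=1}^M\eps^m\nu_m .
\end{equation}
The constants $c_2\ge c_1$ and $c_0>0$ are chosen in the proof of Lemma \ref{remainder}, in this order. They satisfy $\kappa\eps B\le e^{-3}$. We take $\tau_0\le c_0/5$, so that $4\ell\le M$.

We use the truncated series $F^\sigma=\sum_{m\le M}\eps^mF^\sigma_m$ and its rescaling $\bF^\sigma(v)=\sqrt\eps\,F^\sigma(v/\sqrt\eps)$. The part of $\bF$ of degree $n$ is $\bF_n=\sum_m\eps^hF_{m,n}$. By Proposition \ref{large},
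\begin{equation}\label{bF}
\|\bF^\sigma_n\|_\sigma\le c^nk^{3-n},\qquad\|(\bF^\sigma_3)^\perp\|_\sigma\lesssim\eps,\qquad\|\bF^\sigma_1\|_\sigma\lesssim\eps k^2 .
\end{equation}
Moreover
\begin{equation}\label{bflow}
\partial_\sigma\bF+\eps\,\sL_\sigma\bF=D\bF\,\dot C_\sigma\bF+\mathbf r,\qquad\|\mathbf r^\sigma_n\|_\sigma\le c^ne^{-M}k^{3-n}.
\end{equation}
Indeed, $\mathbf r$ consists of the quadratic terms with $m_1+m_2>M$, and $\eps B$ is bounded below by a positive constant. Evaluating $\bF_1^0$ on plane waves, we also see that its symbol satisfies
\begin{equation}\label{symbol}
|\hat\bF^0_1(p)|\lesssim\eps\,(1+|p|_a^2).
\end{equation}

\subsection{The remainder}

We use three classical facts about ferromagnetic $\varphi^4$ measures, which hold for every real $\nu$ and pass to the limit of continuous time (see \cite{GJ}).
\begin{itemize}
\item The moments of $\phi$ are nonnegative (Griffiths' inequality).
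\item For $f\ge0$, the even moments of $\phi(f)$ are bounded by those of a centred Gaussian variable with the same variance \cite{Ne}.
\item The Fourier transform of the two-point function is at most $|p|_a^{-2}$ for $p\ne0$ \cite{FSS}.
\end{itemize}
With $\|\cdot\|_p$ the norm of $L^p(\E)$, the first two facts give, for complex $f$ and even $p$,
\begin{equation}\label{moments}
\|\phi(f)\|_p\le2\sqrt p\,\|\phi(|f|)\|_2,\qquad\|e^{\phi(f)}\|_2\le\exp\|\phi(|f|)\|_2^2 .
\end{equation}
Fix a smooth nonzero $f_0\ge0$ supported in the ball of radius $\frac12$, and positive on its interior. Its Fourier transform is bounded below on $\{|p|\le1\}$, so the third fact gives
\begin{equation}\label{IR}
\|\phi(g)\|_2^2\lesssim\|\phi(f_0*g)\|_2^2+\int_{|p|\ge1}\frac{|\hat g(p)|^2}{|p|^2}\,dp .
\end{equation}
Here $dp$ is the Plancherel measure of $\R\times\Lambda$. Put $\varrho=\|\phi(f_0)\|_2^2$ and $\varrho_0=\sup_a\int_\X f_0^2$. The first term on the right of \eqref{IR} is at most $\varrho\|g\|_{L^1}^2$.

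Let $F(\phi)=\eps\phi^3+\nu\phi=F^\ell(\phi)$ be the bare force.

\begin{lem}\label{remainder}
Suppose that $\varrho\le3\varrho_0$. If $J$ is smooth, compactly supported and $\|J\|_*\le\sqrt M$, then for all $x\in\X$
\[
\Big|\E\Big[e^{\phi(J)}\big(F(\phi)-F^0(CJ)\big)(x)\Big]\Big|\le e^{-M}\,\|e^{\phi(J)}\|_2 .
\]
\end{lem}

\begin{proof}
Let $\xi_\sigma$ be a centred Gaussian process, independent of $\phi$, with covariance $C\chi_\sigma(1-\chi_{\sigma'})$ for $\sigma\le\sigma'$. Put
\[
v_\sigma=\chi_\sigma\phi+\xi_\sigma+C^>_\sigma J,\qquad\text{so that}\quad v_0=CJ,\quad v_\ell=\phi .
\]
Let $P$ be a polynomial in finitely many $v_{\sigma_i}$, and let $O$ be a polynomial. For $\sigma\ge\max_i\sigma_i$ we have
\begin{equation}\label{ibp}
\frac d{d\sigma}\E\big[e^{\phi(J)}P\,O(v_\sigma)\big]=\E\Big[e^{\phi(J)}P\,\big(\sL_\sigma O(v_\sigma)-DO(v_\sigma)\,\dot C_\sigma F(\phi)\big)\Big].
\end{equation}
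To see this, note that if $\phi$ were Gaussian with covariance $C$, then $\chi_\sigma\phi+\xi_\sigma$ would have independent increments with covariance $\dot C_\sigma\,d\sigma$. Weight this Gaussian measure by the interaction in $\{|s|\le S\}$ and integrate by parts. The term coming from $e^{\phi(J)}$ cancels against $\partial_\sigma C^>_\sigma J$. Letting $S\to\infty$ on the fixed lattice gives \eqref{ibp}.

For $0\le r\le M$ let $\delta^r_\sigma=F(\phi)-\sum_{m\le r}\eps^mF^\sigma_m(v_\sigma)$. From \eqref{flow} and \eqref{ibp},
\[
\E\big[e^{\phi(J)}P\,\delta^r_\sigma\big]=\E\big[e^{\phi(J)}P\,\delta^r_\ell\big]-\sum_{m=1}^r\eps^m\int_\sigma^\ell\E\Big[e^{\phi(J)}P\;DF^{\sigma'}_m(v_{\sigma'})\,\dot C_{\sigma'}\,\delta^{r-m}_{\sigma'}\Big]\,d\sigma' .
\]
Start from $r=M$, $\sigma=0$, $P=1$ and iterate, absorbing the new factors into $P$. The iteration stops because $r$ decreases. It writes the quantity to be estimated as a sum, over $i\ge0$ and $m_1+\dots+m_i=\mu\le M$, of the terms
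\begin{equation}\label{chain}
\pm\int_{\sigma_1<\dots<\sigma_i}\E\Big[e^{\phi(J)}\,\big(\eps^{m_1}DF^{\sigma_1}_{m_1}(v_{\sigma_1})\dot C_{\sigma_1}\big)\cdots\big(\eps^{m_i}DF^{\sigma_i}_{m_i}(v_{\sigma_i})\dot C_{\sigma_i}\big)\,\delta_\ell^{M-\mu}\Big].
\end{equation}
Here $\delta^r_\ell=\sum_{r<m\le M}\eps^mF^\ell_m(\phi)$.

Each term contains at most $2M+3$ fields, and we apply H\"older's inequality with the exponent $p=4M+6$ for each of them. We claim that
\[
\|\partial^\alpha v_\sigma(y)\|_p\le c_3\sqrt M\,k^{1+|\alpha|},\qquad|\alpha|\le1,
\]
where only $\alpha=0$ and $y\in\X$ are needed for $\sigma>\ell-1$. Indeed, for $\sigma\le\ell-1$ the kernel of $\partial^\alpha\chi_\sigma$ has $L^1$ norm $O(k^{|\alpha|})$ and $L^2$ norm $O(k^{2+|\alpha|})$. So \eqref{moments} and \eqref{IR}, with the integral split at $|p|=k$, give the bound for $\chi_\sigma\phi$. For $\sigma>\ell-1$ we use in addition $\|\phi(y)\|_2\lesssim a^{-1}$, which also follows from \eqref{IR}. The term $\xi_\sigma$ is Gaussian with covariance at most $C\chi_\sigma$, and $C^>_\sigma J$ is bounded by \eqref{Cj}.

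Choose $c_2\ge\max(1,c_1,c_3^2)$. By Proposition \ref{large} and \eqref{kernel}, a factor of order $m$ in \eqref{chain} contributes at most
\[
c\,\eps^m\sum_nn\,\kappa^mB^h(c_3^2M)^{m-h}\le(\kappa_1\eps B)^m ,
\]
for a constant $\kappa_1\ge\kappa$. Similarly $\eps^mF^\ell_m(\phi)$ contributes at most $\sqrt B\,a^{-3}(\kappa_1\eps B)^m$. Choose $c_0$ so that $\kappa_1\eps B\le e^{-3}$. There are $\binom Mi$ sequences of length $i$, and the domain of integration has volume $\ell^i/i!$. The total is therefore at most $\|e^{\phi(J)}\|_2$ times
\[
2\sqrt B\,a^{-3}e^{-3M}\sum_i\binom Mi\frac{\ell^i}{i!}\le2\sqrt B\,e^{4\ell}\,2^Me^{-3M}\le e^{-M}.\qedhere
\]
\end{proof}

The next lemma removes the assumption on $\varrho$. We use the Schwinger--Dyson equation
\begin{equation}\label{sd}
\E\big[e^{\phi(J)}\phi\big]=CJ\;\E\big[e^{\phi(J)}\big]-C\,\E\big[e^{\phi(J)}F(\phi)\big].
\end{equation}

\begin{lem}\label{apriori}
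We have $\varrho\le2\varrho_0$. If $\mathcal K\subset\R^4$ is compact and $\eps\le\eps_0(\mathcal K)$, then $\|\phi(|J|)\|_2\le c\|J\|_*$ for all $J$ supported in $\mathcal K$, with $c$ independent of $\mathcal K$.
\end{lem}

\begin{proof}
Suppose that $\varrho\le3\varrho_0$. Apply Lemma \ref{remainder} and \eqref{sd} to $J=zf_0$ with $|z|=1$, and extract the coefficient of $z$. This gives, uniformly in $x$,
\begin{equation}\label{two}
\E\big[\phi(f_0)\,\phi(f_0(\cdot-x))\big]=S(x)+O(e^{-M}),\qquad\hat S(p)=\frac{|\hat f_0(p)|^2}{1+|p|_a^2}\,\big(1+O(\eps)\big),
\end{equation}
where we used \eqref{symbol}. Taking $x=0$, we see that $\varrho\le3\varrho_0$ implies $\varrho\le2\varrho_0$.

Now keep $\eps$ and $L/a$ fixed and let $\ell$ increase from $3$ to its given value. The numbers $\nu_m$, and hence $\varrho$, depend continuously on $\ell$. At $\ell=3$ we have $\nu=O(\eps)$ by \eqref{bF}. The action is then convex, and the Brascamp--Lieb inequality \cite{BL} gives $\varrho\le\varrho_0/(1+\nu)\le2\varrho_0$. By continuity, $\varrho\le2\varrho_0$ for all $\ell$.

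Finally let $g=\delta(s)\,|f(x)|$. By \eqref{IR} and \eqref{two}, after integration over $p_0$,
\[
\|\phi(g)\|_2^2\lesssim\|f\|^2_{L^2(\Lambda)}+e^{-M}\|f\|^2_{L^1(\Lambda)} .
\]
The second term is smaller than the first when $f$ has bounded support and $\eps$ is small. Minkowski's inequality in $s$ completes the proof.
\end{proof}

Set $Z(j)=\E\,e^{\phi(j)/\sqrt\eps}$. When $Z(j)\neq0$, define the mean field
\[
\sm(j)=\sqrt\eps\;Z(j)^{-1}\,\E\big[\phi\,e^{\phi(j)/\sqrt\eps}\big].
\]

\begin{prop}\label{complex}
There is $\rho>0$ such that the following holds for every compact $\mathcal K$ and $\eps\le\eps_0(\mathcal K)$. On the ball of smooth complex $j$ supported in $\mathcal K$ with $\|j\|_*<\rho$, the function $Z$ does not vanish, $|\log Z|\lesssim1/\eps$, and
\begin{equation}\label{mean}
\sm(j)=Cj-C\,\bF^0(Cj)+O(e^{-M/2})\quad\text{uniformly on }\X .
\end{equation}
\end{prop}

\begin{proof}
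For $0\le r\le1$ define $W(r)$ by $W(0)=0$ and
\[
\eps\,W'(r)=r\,(j,Cj)-\big(Cj,\bF^0(rCj)\big).
\]
For small $\rho$ we have $|W|\le c\rho^2/\eps$, with $c$ independent of $\mathcal K$. This follows from \eqref{Cj} and \eqref{symbol} for the linear part of $\bF^0$. For the other parts it follows from \eqref{Cj} and \eqref{bF}, with two factors estimated in $L^2$ and the rest in $L^\infty$. By \eqref{moments} and Lemma \ref{apriori}, also $\|e^{r\phi(j)/\sqrt\eps}\|_2\le e^{c\rho^2/\eps}$.

Choose $\rho$ so that $c\rho^2/\eps\le M/8$ and $\rho^2/\eps\le M$. Lemma \ref{remainder} and \eqref{sd} give
\[
\Big|\frac d{dr}\big(e^{-W(r)}Z(rj)\big)\Big|\le\eps^{-1/2}\|Cj\|_{L^1}\,e^{-3M/4}.
\]
Hence $Z(j)=e^{W(1)}(1+O(e^{-M/2}))$. Dividing \eqref{sd} by $Z(j)$ and using Lemma \ref{remainder} again, we obtain \eqref{mean}.
\end{proof}

\subsection{The effective coupling}

Let $\lambda_\sigma=\bF^\sigma_3(1)$ be the coupling at scale $\sigma$, so that $\lambda_\ell=1$.

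\begin{lem}\label{running}
If $\tau_0$ is small enough, then $|\lambda_\sigma-\lambda|\lesssim\eps(1+\sigma)$.
\end{lem}

\begin{proof}
By \eqref{bF} and \eqref{bflow}, $|\partial_\sigma\lambda_\sigma|\lesssim\eps$. So $\frac12\le\lambda_\sigma\le2$ if $\tau_0$ is small. The same two formulas give
\[
\partial_\sigma\bF_5=3\lambda_\sigma^2\,v^2\dot C_\sigma(v^3)+O(\eps k^{-2})
\]
in the norm $\|\cdot\|_\sigma$. Integrating from $\ell$, we get
\[
\bF^\sigma_5=-3\lambda_\sigma^2\,v^2\,C^>_\sigma(v^3)+O(\eps k^{-2}).
\]

For $\sigma>1$ the operators $\dot C_\sigma$ and $C^>_\sigma$ annihilate constants. In the part of degree three of \eqref{bflow}, evaluated at $v=1$, the quadratic term therefore vanishes. For the same reason, only the six contractions between $v^2$ and $v^3$ contribute to $\sL_\sigma\bF_5$. Thus
\[
\partial_\sigma\lambda_\sigma=18\,\eps\lambda_\sigma^2\int_\X C^>_\sigma\,\dot C^\per_\sigma+O(\eps^2).
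\]
Removing the periodization changes the integral by $O(k^{-3})$. By Plancherel's formula, for $1<\sigma\le\ell-1$,
\[
\int_\X C^>_\sigma\dot C_\sigma=\int\frac{(1-\chi_\sigma)\,\partial_\sigma\chi_\sigma}{(1+|p|_a^2)^2}\,\frac{d^4p}{(2\pi)^4}=\frac1{16\pi^2}+O(k^{-2}+a^2k^2).
\]
The errors are integrable in $\sigma$, and the two end intervals contribute $O(\eps)$ to $\lambda_\sigma$. Since $\eps^2\ell\lesssim\eps$, we conclude that
\[
\frac1{\lambda_\sigma}=1+\frac9{8\pi^2}\,\eps(\ell-\sigma)+O(\eps).\qedhere
\]
\end{proof}

We compare $\bF$ with the classical force at coupling $\lambda$. It is the power series defined by
\begin{equation}\label{tree}
\bT^\sigma(v)=\lambda U^3,\qquad\text{where}\quad v=U+\lambda\,C^>_\sigma(U^3).
\end{equation}
Iteration shows that $\|\bT^\sigma_n\|_\sigma\le c^nk^{3-n}$. Differentiating \eqref{tree} at fixed $U$ shows that $\partial_\sigma\bT=D\bT\,\dot C_\sigma\bT$. Put $\bE=\bF-\bT$.

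\begin{lem}\label{diff}
We have $\|\bE^\sigma_n\|_\sigma\le c^n\eps(1+\sigma)k^{3-n}$.
\end{lem}

\begin{proof}
Let $d_n=\sup_\sigma(1+\sigma)^{-1}k^{n-3}\|\bE^\sigma_n\|_\sigma$. We know that $d_n\le c^n$. Also $d_1+d_3\lesssim\eps$, by \eqref{bF} and Lemma \ref{running}. The equation for $\bE$ is
\begin{equation}\label{Eflow}
\partial_\sigma\bE=D\bE\,\dot C_\sigma\bF+D\bT\,\dot C_\sigma\bE-\eps\,\sL_\sigma\bF+\mathbf r .
\end{equation}
For $n\ge5$ we integrate it from $\ell$, where $\bE_n$ vanishes. The gain $1/(n-3)$ compensates for the factor $n$ in \eqref{alg1}, and we obtain
\[
d_n\lesssim\eps\,d_n+\sum_{3\le n'\le n}c^{n'}d_{n+1-n'}+\eps\,c^n .
\]
Multiply by $z^n$, with $z>0$ small, and sum. This gives $\sum_nz^nd_n\lesssim(\eps+z^2)\sum_nz^nd_n+\eps$, and the lemma follows.
\end{proof}

For $U\in C^2_b$ with small $C^1$ norm, let $V=3\lambda U^2$ and $G_U=(C^{-1}+V)^{-1}$. We decrease $\rho$ so that the series in Lemma \ref{diff} converge for the fields below.

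\begin{prop}\label{oneloop}
For $j$ as in Proposition \ref{complex}, let $U$ be the small solution of $C^{-1}U+\lambda U^3=j$. Then
\begin{equation}\label{mean1}
\sm(j)=U-\eps\,G_UN(U)+O(e^{-M/2}).
\end{equation}
The map $N$ is analytic, $\|N(U)\|_\infty\lesssim1+\|U\|_{C^2}$, and $N(U^\theta)=N(U)^\theta$.

Assume moreover {\rm(A1)}, and fix $U\in C_c^\infty(\R^4)$ with small $C^1$ norm and $Y,Y'^\theta\in\T$. Then, with $G=(-\Delta+1+V)^{-1}$ the Green function on $\R^4$,
\begin{equation}\label{bubble}
\lim_{\eps\to0}\big(Y',DN(U)\,Y\big)=-18\lambda^2\iint(UY')(x)\,G(x,x')^2\,(UY)(x')\,dx\,dx' .
\end{equation}
\end{prop}

\begin{proof}
Let $v^\sigma=U+\lambda C^>_\sigma(U^3)$ and
\[
N_\sigma(U)=\eps^{-1}(1+VC^>_\sigma)\,\bE^\sigma(v^\sigma),\qquad N=N_0 .
\]
Since $v^0=Cj$ and $C(1+VC)^{-1}=G_U$, formula \eqref{mean1} follows from \eqref{mean} and \eqref{tree}. The bound on $N$ follows from Lemma \ref{diff}. The symmetry holds because all the forms are real and reflection invariant.

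Put $R=(1+C^>_\sigma V)^{-1}$ and $G^>_\sigma=RC^>_\sigma$, so that $\partial_\sigma G^>_\sigma=-R\,\dot C_\sigma R^T$. Differentiating \eqref{tree} once and twice in $v$ gives, at $v=v^\sigma$,
\[
D\bT=VR,\qquad(1+VC^>_\sigma)\,\sL_\sigma\bT(x)=3\lambda U(x)\,(R\,\dot C_\sigma R^T)(x,x).
\]
Keep $\sigma$ in a bounded interval. We have $\partial_\sigma v^\sigma=-\dot C_\sigma\bT(v^\sigma)$, so \eqref{Eflow} and Lemma \ref{diff} give
\[
\partial_\sigma\big(\bE^\sigma(v^\sigma)\big)=VR\,\dot C_\sigma\,\bE^\sigma(v^\sigma)-\eps\,\sL_\sigma\bT(v^\sigma)+O(\eps^2).
\]
In $\partial_\sigma N_\sigma$ the first term cancels against the derivative of $1+VC^>_\sigma$. After integration we find
\begin{equation}\label{transport}
N(U)(x)=N_\sigma(U)(x)+3\lambda U(x)\,(G_U-G^>_\sigma)(x,x)+O_\sigma(\eps).
\end{equation}
This holds in a complex neighbourhood of $U$ in $C^2_b$, so it may be differentiated in the direction $Y$. Pair the result with $Y'$. All terms containing the product $YY'$ vanish, and the second term of \eqref{transport} gives
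\[
-18\lambda^2\iint(UY')(x)\,\big(G_U^2-(G^>_\sigma)^2\big)(x,x')\,(UY)(x')\,dx\,dx' .
\]

Both $Y$ and $Y'$ vanish to infinite order at $s=0$, so $|Y'(x)Y(x')|\lesssim|s-s'|^4$. By the Neumann series, $G_U$ is dominated by the free lattice Green function with squared mass $\frac12$, and it converges to $G$ off the diagonal. By dominated convergence, the term with $G_U$ tends to the right side of \eqref{bubble}. It remains to show that the other two contributions tend to zero as $\sigma\to\infty$, uniformly in $\eps$.

Write $G^>_\sigma=C^>_\sigma-C^>_\sigma VC^>_\sigma R^T$. By \eqref{kernel}, $\|s^2C^{>,\per}_\sigma\|_{L^2}\lesssim k^{-2}$. Also $\|\dot C_{\sigma'}V\|_{HS}\lesssim1$ and $\|\dot C_{\sigma''}\|\lesssim e^{-2\sigma''}$. Taking the Hilbert--Schmidt norm on the factor with the lower scale, we get $\|C^>_\sigma VC^>_\sigma\|_{HS}\lesssim k^{-2}$. The term with $G^>_\sigma$ is therefore $O(k^{-4})$.

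Finally, with $g=(1+C^>_\sigma V)Y$ and $g'=(1+C^>_\sigma V)Y'$,
\[
\big(Y',DN_\sigma(U)Y\big)=\eps^{-1}\big(g',D\bE^\sigma(v^\sigma)\,g\big).
\]
The third moment bound for $C^>_\sigma$ gives
\[
|\partial^\alpha g|\lesssim\min\big(1,\ k^{-1}+\max(-s,0)\big)^3\quad(|\alpha|\le2),\qquad\|g'\|_{L^1}\lesssim1,\qquad\|g'\|_{L^1(s<0)}\lesssim k^{-3}.
\]
By Lemma \ref{diff}, and because of the weight $(1+k|y|)^3$ in the norm, the function $\eps^{-1}D\bE^\sigma(v^\sigma)g$ is $O((1+\sigma)k^2)$ everywhere and $O((1+\sigma)k^{-1})$ on $\{s\ge0\}$. So this contribution is $O((1+\sigma)k^{-1})$.
\end{proof}

\section{Propagation of coherent states}\label{s4}

\subsection{Classical field equation}

\begin{lem}\label{lift}
Let $\rho_0>0$. If $(u_0,u_1)\in C_c^\infty(\R^3)^2$ is real and small enough in $H^6\times H^5$, then the solution of \eqref{nlkg} with these data is global and satisfies {\rm(A2)}.
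\end{lem}

\begin{proof}
Let $w=(1-\Delta_x)^{1/2}$. The dispersive estimate $\|e^{itw}w^{-6}\|_{L^1\to L^\infty}\lesssim(1+|t|)^{-3/2}$ is integrable in time. By the $TT^*$ argument, $\|e^{itw}f\|_{L^2_tL^\infty_x}\lesssim\|f\|_{H^3}$. Since $\|u^3\|_{L^1H^5}\lesssim\|u\|_{L^2L^\infty}^2\|u\|_{L^\infty H^5}$, a bootstrap shows that $(u,\partial_tu)$ stays small in $H^6\times H^5$ for all times. The solution is smooth, and it has compact support in $x$ by finite speed of propagation.

Let $\zeta\in C_c^\infty(\R)$ be even and equal to $1$ near $0$. For $t$ in a bounded interval put
\[
U_t=\zeta(s)\,(u-is\,\partial_tu)+\sum_{n\ge2}\zeta(s/\delta_n)\,\frac{(-is)^n}{n!}\,\partial_t^nu .
\]
If $\delta_n\to0$ fast enough, the series converges in $C^\infty$, as in Borel's lemma, and its contribution to the norm in (A2) is as small as we wish. The conditions in (A2) are convex, so a partition of unity in $t$ completes the construction.
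\end{proof}

From now on we assume (A1) and (A2), with $\rho_0$ so small that $\|j_t+j_t^\theta\|_*\le\rho/2$. We restrict $t$ to a bounded interval $I$ containing $0$, and often drop the index $t$. Let $\D=i\partial_t+\partial_s$. By (A2), $\D U$ vanishes to infinite order at $s=0$. Therefore
\begin{equation}\label{Y}
Y=1_{\{s<0\}}\D U\in\T,\qquad\D U=Y-Y^\theta,\qquad\D j=AY .
\end{equation}

\subsection{Time-dependent quadratic dynamics}

Let $K\in\T$ and $y=GK$, so that $Ay=0$ on $\{s>0\}$. Two applications of Green's formula on this half-space give
\begin{equation}\label{green}
\la K,K\ra_t=-2\,\mathrm{Re}\int\bar y\,\partial_sy\,\Big|_{s=0}dx=2\int_{s>0}|\nabla y|^2+\big(1+3\lambda\,\mathrm{Re}\,U^2\big)|y|^2 .\end{equation}
We may thus identify $[K]_t$ with the restriction of $y$ to $\{s>0\}$, and the norm is equivalent to that of $H^1$. In particular $[K]_t$ is defined for every $K\in L^2$ supported in $\{s\le0\}$.

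It is also defined for a point mass at $x=(s,\mathbf x)$ with $s<0$. Indeed $|G(x,x')|\lesssim|x-x'|^{-2}$, so $\|[\delta_x]_t\|^2\lesssim s^{-2}$. Since $Y$ is flat at $s=0$, the quadratic expression
\[
q_t=-3\lambda\int(UY)(x):\!\eta(x)^2\!:dx
\]
defines vectors $[q_tQ]_t\in\mathcal F_t$ as absolutely convergent integrals. Their scalar products are again Gaussian moments. Let $\mathcal B_t$ be the sum of the operator $-3\lambda\int(UY)(x)\,\fa^*([\delta_x]_t)^2dx$ and its adjoint.

By a \emph{family of polynomials} we mean a finite sum $Q_t=\sum c(t)\prod_i\eta(K_i(t))$, with $C^1$ coefficients and with $K_i(t)\in\T$ smooth in $t$ and of bounded support. The operator $\D$ acts on such a family by the Leibniz rule, as $i\partial_t$ on the coefficients and as $i\partial_t+\partial_s$ on the $K_i$.

\begin{prop}\label{quad}
There are unitary Bogoliubov transformations $\mathcal U(t):\mathcal F_0\to\mathcal F_t$ with the following property. For every polynomial $Q$ and every $\delta>0$ there is a family $Q_t$ such that
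\[
\sup_{t\in I}\big\|[Q_t]_t-\mathcal U(t)[Q]_0\big\|+\int_I\big\|[(\D+q_t)Q_t]_t\big\|\,dt\le\delta .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the generator.} For a smooth family $K\in\T$ put $\mathcal AK=\D K-6\lambda UY\,GK$. Let $K'$ be another such family, and let $y=GK$, $y'=GK'$. From $\D A=A\D+6\lambda U\,\D U$ and an integration by parts in $s$ we get, for test functions of arbitrary support,
\begin{equation}\label{leib}
i\partial_t(K',GK)=(\D K',y)+(y',\D K)-6\lambda\int U\,(\D U)\,y'y .
\end{equation}
Replace $K'$ by $K'^\theta$ and use $\D K'^\theta=-(\D K')^\theta$ and \eqref{Y}. This gives
\begin{equation}\label{sym}
i\partial_t\la K',K\ra_t=\la K',\mathcal AK\ra_t-\la\mathcal AK',K\ra_t .
\end{equation}

Next let $E_K=e^{\eta(K)-(K,GK)/2}$, which corresponds to the exponential vector $e^{\fa^*([K])}\Omega_t$. By Wick's theorem and \eqref{leib} with $K'=K$,
\[
(\D+q)E_K=\;:\!\big(\eta(\mathcal AK)+q\big)E_K\!:-\;3\lambda\Big(\int UY^\theta y^2\Big)E_K .
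\]
The last term is the action of the annihilation part of $\mathcal B_t$. Hence
\begin{equation}\label{gen}
[(\D+q)E_K]_t=\big(\fa^*([\mathcal AK]_t)+\mathcal B_t\big)\,[E_K]_t .
\end{equation}
The corresponding formula for Wick monomials follows by expanding in $K$.

\emph{Step 2: a moving orthonormal basis.} Let $\mathcal E=H^{1/2}(\R^3)\oplus H^{-1/2}(\R^3)$. The Cauchy data of a function $y$ on $\R^4$ are $(y,i\partial_sy)|_{s=0}$. For $\by=(y_0,y_1)\in\mathcal E$ let $\beta_\by=\delta'(s)\,y_0-i\delta(s)\,y_1$. With $w=(1-\Delta_x)^{1/2}$ we have
\[
(1-\Delta)^{-1}\beta_\by=-\tfrac12e^{-w|s|}\big(\mathrm{sgn}(s)\,y_0+iw^{-1}y_1\big).
\]
By the resolvent identity, $G\beta_\by$ is therefore in $H^1$ on each half-space, with norm at most $c\|\by\|_{\mathcal E}$. Let $\Pi_t\by$ be the restriction of $-G\beta_\by$ to $\{s>0\}$.

If $\by$ is smooth and compactly supported, Borel's lemma gives $\tilde y\in C_c^\infty(\R^4)$ with Cauchy data $\by$ such that $A\tilde y$ is flat at $s=0$. Then $K=1_{\{s<0\}}A\tilde y\in\T$, and
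\begin{equation}\label{layer}
GK=1_{\{s<0\}}\tilde y-G\beta_\by,\qquad[K]_t=\Pi_t\by .
\end{equation}
So $\Pi_t$ maps $\mathcal E$ boundedly into $\h_t$. Conversely, an element $y\in\h_t$ has Cauchy data $\by\in\mathcal E$, and $A(1_{\{s>0\}}y)=-\beta_\by$. Thus taking Cauchy data is a bounded right inverse of $\Pi_t$.

Now let $\by$ and $\tilde y$ depend smoothly on $t$. The function $A\D\tilde y$ is flat at $s=0$, and the Cauchy data of $\D\tilde y$ are $i(\partial_t\by-\mathcal L_t\by)$. Here
\[
\mathcal L_t(y_0,y_1)=\big(y_1,\ (\Delta_x-1-3\lambda u(t)^2)\,y_0\big)
\]
generates the linearization of \eqref{nlkg}. Since $\D K=1_{\{s<0\}}A\D\tilde y+6\lambda UY\tilde y$, formula \eqref{layer} yields
\begin{equation}\label{onep}
[\mathcal AK]_t=\Pi_t\big(i(\partial_t\by-\mathcal L_t\by)+\mathcal R_t\by\big),
\end{equation}
where $\mathcal R_t\by$ denotes the Cauchy data of $[6\lambda UY\,G\beta_\by]_t$. The operator $\mathcal R_t$ is bounded on $\mathcal E$ and continuous in $t$. The equation $\partial_t\by=\mathcal L_t\by+i\mathcal R_t\by$ is therefore well posed in $\mathcal E$.

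Given a solution, approximate its initial value and the forcing term $i\mathcal R_t\by(t)$ by smooth compactly supported ones, and solve the forced linearized equation. By finite speed of propagation, \eqref{layer} and \eqref{onep}, we obtain smooth families $K(t)\in\T$ for which
\begin{equation}\label{approx}
\sup_{t\in I}\Big(\big\|[K(t)]_t-\Pi_t\by(t)\big\|+\big\|[\mathcal AK(t)]_t\big\|\Big)
\end{equation}
is arbitrarily small. By \eqref{sym}, the map $\Pi_0\by(0)\mapsto\Pi_t\by(t)$ is then well defined and isometric. It is onto, since the equation can be solved backwards. It carries an orthonormal basis of $\h_0$ to an orthonormal basis $(e_r(t))_{r\ge1}$ of $\h_t$.

\emph{Step 3: the Fock space.} Use this basis to identify all the $\mathcal F_t$ with one Fock space, whose number operator we call $\mathsf N$. The pair creation kernel $b_t=[q_t]_t$ of $\mathcal B_t$ is bounded in norm and has continuous coefficients. Let $P_n$ project onto the states with at most $n$ particles, all in the first $n$ modes. For $\Psi$ in the range of some $P_{n_0}$, solve
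\[
i\partial_t\Psi_n+P_n\mathcal B_t\Psi_n=0,\qquad\Psi_n(0)=\Psi .
\]
The operator $\mathcal B_t$ changes $\mathsf N$ by $2$, and $\|\mathcal B_t\Phi\|\lesssim\|(\mathsf N+2)\Phi\|$. So Gronwall's lemma bounds $\|(\mathsf N+2)^2\Psi_n\|$ uniformly in $n$. It follows that
\[
\|(i\partial_t+\mathcal B_t)\Psi_n\|\lesssim\|(1-P_n)b_t\|+1/n ,
\]
which tends to zero in $L^1(I)$. Since $\mathcal B_t$ is symmetric, $\Psi_n(t)$ converges uniformly on $I$. The limit defines an isometry $\mathcal U(t)$, which is unitary because the construction can be run backwards. It is the propagator of the quadratic Hamiltonian $-\mathcal B_t$.

Finally, approximate $[Q]_0$ by such a $\Psi$ and fix a large $n$. Write $\Psi_n(t)$ as a polynomial in $\fa^*(e_1(t)),\dots,\fa^*(e_n(t))$ applied to $\Omega_t$. Let $Q_t$ be the same Wick polynomial in $\eta(K_1(t)),\dots,\eta(K_n(t))$, where $K_r$ approximates $e_r$ in the sense of \eqref{approx}. By \eqref{gen}, $[Q_t]_t$ and $[(\D+q)Q_t]_t$ are as close as we wish to $\Psi_n$ and $(i\partial_t+\mathcal B_t)\Psi_n$.
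\end{proof}

\subsection{Proof of the main result}

Write $\eta=\phi-U_t/\sqrt\eps$. On smooth functions, the lattice and continuum Laplacians differ by $O(a^2)$, which is negligible even after division by $\eps$. The same applies to the difference between $U_t$ and the lattice solution with source $j_t+j_t^\theta$. We do not display these errors.

Define an operator on polynomials by
\[
\mathcal XQ=\Big(\eps^{-1/2}\eta(AY)+\big(Y,N(U)\big)\Big)Q-\eps^{-1/2}\,DQ(\eta)\,Y .
\]
The next lemma says that it acts in the limit as multiplication by $q_t$.

\begin{lem}\label{gram}
For all polynomials $Q,Q'$,
\[
\lim_{\eps\to0}\big\|\Xi_t(Q'+\mathcal XQ)\big\|=\big\|[Q'+q_tQ]_t\big\| .
\]
If $Q$ and $Q'$ are families, the left side is bounded uniformly in $\eps$ and $t\in I$.
\end{lem}

\begin{proof}
By \eqref{fk}, scalar products of the vectors $\Xi_t(\cdot)$ are normalized expectations with the source $\mathbf j=j_t+j_t^\theta$. It is enough to compute them for exponentials $e^{\eta(K_1)}$ and $e^{\eta(K_2)}$, locally uniformly when $K_1,K_2$ range over a finite-dimensional subspace of $\T$. Cauchy's formula then gives the result for polynomials.

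Put $K=K_1+K_2^\theta$ and $y=G_UK$. Let $\la\cdot\ra_K$ be the normalized expectation with source $\mathbf j+\sqrt\eps K$. The solution of the classical lattice equation with this source is
\[
U_K=U+\sqrt\eps\,y-3\lambda\eps\,G_U(Uy^2)+O(\eps^{3/2}).
\]
So \eqref{mean1} gives
\begin{equation}\label{etamean}
\la\eta\ra_K=y-\sqrt\eps\;G_U\big(3\lambda Uy^2+N(U)\big)+O(\eps).
\end{equation}
Integrating this along the segment from $0$ to $K$, we get $\la e^{\eta(K)}\ra_0\to e^{(K,GK)/2}$. This settles the scalar products without $\mathcal X$.

Next, $\mathcal Xe^{\eta(K_1)}=X_1e^{\eta(K_1)}$, where
\[
X_1=\eps^{-1/2}\big(\eta(AY)-(Y,K_1)\big)+\big(Y,N(U)\big).
\]
Define $X_2$ in the same way with $K_2$. Since $Y$ and $K_2^\theta$ are supported in opposite half-spaces, $(AY,y)=(Y,K)=(Y,K_1)$. Therefore \eqref{etamean} gives
\begin{equation}\label{m1}
\la X_1\ra_K\to-3\lambda\int UYy^2,\qquad\la X_2^\theta\ra_K\to-3\lambda\int UY^\theta y^2 .
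\end{equation}

The covariance of $X_2^\theta$ and $X_1$ is $\eps^{-1}\big(AY^\theta,D\sm(\mathbf j+\sqrt\eps K)\,AY\big)$. By analyticity we may differentiate \eqref{mean1}. Its first term has derivative $G_{U_K}=(A+W)^{-1}$, where $W=6\lambda\sqrt\eps\,Uy+O(\eps)$. We have
\[
A(A+W)^{-1}A=A-W+W(A+W)^{-1}W,\qquad\big(Y^\theta,(A-W)Y\big)=0 .
\]
The second identity holds because $A-W$ is local in $s$. The contribution of the first term of \eqref{mean1} therefore tends to $36\lambda^2\big(UY^\theta y,\,G(UYy)\big)$. The second term of \eqref{mean1} contributes
\[
-\big(Y^\theta,DN(U)Y\big)+6\lambda\big(Y^\theta,\,UY\,G_UN(U)\big)+O(\sqrt\eps).
\]
The middle term vanishes because $Y^\theta Y=0$. By \eqref{bubble}, the covariance tends to
\begin{equation}\label{m2}
36\lambda^2\big(UY^\theta y,\,G(UYy)\big)+18\lambda^2\iint(UY^\theta)(x)\,G(x,x')^2\,(UY)(x')\,dx\,dx' .
\end{equation}

Now \eqref{m1} and \eqref{m2} are exactly the means and the covariance of $q_t$ and $q_t^\theta$ for a Gaussian field with covariance $G$ and mean $y=GK$. Hence all the scalar products converge to the corresponding ones in $\mathcal F_t$. The bounds used are uniform for $t\in I$.
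\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{gram} with $Q=0$ gives the convergence of the norms.

Let $K=K(t)\in\T$ be a smooth family. By \eqref{fk}, $i\partial_t-H$ acts on $[e^{\phi(f_t)}]$ by inserting $\phi(\D f_t)$. Apply this with $f_t=j_t/\sqrt\eps+K$, and use \eqref{Y} together with the identity
\[
(U,\D K)-i\partial_t(U,K)=-(Y,K).
\]
We obtain, for exponentials and hence for every family of polynomials,
\begin{equation}\label{exact}
(i\partial_t-H)\,\Xi_t(Q_t)=\Xi_t\big((\D+\mathcal X+\gamma_\eps(t))\,Q_t\big).
\end{equation}
Here $\gamma_\eps(t)$ is a number that does not depend on $Q_t$.

Take $Q_t=1$. The vector $\Xi_t(1)$ is normalized, so its scalar product with the left side of \eqref{exact} is real. By \eqref{etamean}, $\la\Xi_t(1),\Xi_t(\mathcal X1)\ra\to0$. Thus $\mathrm{Im}\,\gamma_\eps\to0$ uniformly on $I$. Put
\[
\omega_\eps(t)=\int_0^t\mathrm{Re}\,\gamma_\eps(t')\,dt' .
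\]

Given $Q$ and $\delta>0$, take the family $Q_t$ of Proposition \ref{quad}. Denote its value at $t=0$ by $Q_0$. Duhamel's formula and \eqref{exact} give, for $t\in I$,
\[
\big\|e^{-itH}\Xi_0(Q)-e^{i\omega_\eps(t)}\Xi_t(Q_t)\big\|\le\|\Xi_0(Q-Q_0)\|+\int_I\big\|\Xi_{t'}\big((\D+\mathcal X+i\,\mathrm{Im}\,\gamma_\eps)Q_{t'}\big)\big\|\,dt' .
\]
By Lemma \ref{gram} and dominated convergence, the upper limit of the right side is at most $\delta$. Also $\|\Xi_t(Q_t-Q')\|\to\|[Q_t-Q']_t\|$, and this limit is within $\delta$ of $\|\mathcal U(t)[Q]_0-[Q']_t\|$. Since $\delta$ is arbitrary, \eqref{mainlim} follows.

It remains to prove \eqref{conc}. The sharp-time source $K_f=\delta(s)f(x)$ is a weak limit of smooth sources with bounded norm $\|\cdot\|_*$. So the bound $|\log Z|\lesssim1/\eps$ of Proposition \ref{complex} persists when a small complex multiple of $K_f$ is added to the source. By Cauchy's estimates, the joint cumulants of order $r\ge2$ of $\eta(K_f)$ and of any finite number of variables $\eta(K)$, $K\in C_c^\infty(\R^4)$, are $O(\eps^{r/2-1})$. Their means are $O(\sqrt\eps)$ by \eqref{etamean}. All their joint moments are therefore bounded, and in particular $\|\Xi_t(\eta(K_f)Q)\|=O(1)$. Since $U_t(0,\cdot)=u(t)$, this is \eqref{conc}.
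\end{proof}

\begin{remark}\label{slow}
Suppose only that $a\le\eps$ and $\eps\log(1/a)\to\tau\in[0,\tau_0)$. Build the coherent states from the solution with the same Cauchy data and with the coupling $\lambda_\eps=(1+9\eps\ell/8\pi^2)^{-1}$ of Section \ref{s3}. The construction of Lemma \ref{lift} can be made continuous in the coupling, so $U_t$ converges in $C_c^\infty$. The cancellations in Lemma \ref{gram} are exact for each $\eps$, up to errors $O(a^2/\eps)$, and Proposition \ref{quad} is used only for the limit. So Theorem \ref{main} remains true, with the $\eps$-dependent solution in \eqref{conc}. In this range of cutoffs, the limit equation has the bare coupling exactly when $\eps\log(1/a)\to0$.
\end{remark}

\end{document}
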